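# The matrix Bochner–Krall problem: a classification of the weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all $N\times N$ weight matrices on an interval that admit a symmetric differential operator, of any order, with a basis of polynomial eigenfunctions and eigenvalues of finite multiplicity. Every such weight is a matrix Christoffel transform, with zeros only at the endpoints, of a direct sum of explicit second-order models. The models are the classical weights, one family of $2\times2$ hypergeometric weights, and their images under quadratic and Chebyshev maps. We assume nothing about the leading coefficient of the operator or about the algebra $\mathcal D(W)$ of all eigenoperators.

## 1. The problem and the result

### 1.1. Previous results

Álvarez-Fernández, Ariznabarreta, García-Ardila, Mañas and Marcellán [1] extended the Christoffel formula to matrix weights. Their examples show that several families of matrix orthogonal polynomials satisfying differential equations come from classical weights by Christoffel transformations. We determine how far this holds in general.

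The underlying question goes back to Bochner [3], who classified the scalar families of order two. Krall [15] posed the problem for arbitrary order, and Durán [12] posed it for matrix weights in order two. The strongest earlier results are the following.

* **Scalar weights, any order.** Kwon and Lee [16] settled the compactly supported case. Castillo and Shapiro [9] recently solved the whole scalar problem.
* **Matrix weights, order two.** Casper and Yakimov [8] assume that the leading coefficient is positive and that the algebra $\mathcal D(W)$ is *full*. They prove that $W$ is then a Darboux transform of a sum of classical weights $w_j$, and that
$$W=T^*\operatorname{diag}(w_1,\dots,w_N)\,T\quad\text{with $T$ rational.}\tag{1.1}$$
* **Without fullness.** Bono Parisi and Pacharoni [4, 5] found solutions for which fullness fails, in every size $N\ge2$. Special classes of $2\times 2$ operators are studied in [6, 7]. To our knowledge no general structure theorem was known, even in order two.

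### 1.2. Definitions

After an affine change of variable, the interval $I$ is $(0,1)$, $(0,\infty)$ or $\mathbb R$. Put $\sigma=x(1-x)$, $x$ or $1$ respectively, and let $\partial I$ be the set of finite endpoints.

A *weight* is a smooth positive definite $N\times N$ function $W$ on $I$ with finite moments. Let $\mu$ be $W\,dx$ plus positive semidefinite point masses, possibly zero, on $\partial I$. On the space of columns $\mathcal P=\mathbb C[x]^N$ put $\langle f,h\rangle=\int h^*\,d\mu\, f$.

Write $A^\sharp(z)=A(\bar z)^*$. For an operator $D=\sum_{j\le m}A_j\partial^j$ with polynomial matrix coefficients, let $D^*=\sum(-\partial)^jA_j^\sharp$.

**Definition.** $W$ is a *Bochner–Krall weight* if, for some such $\mu$ and $D$:

* **(B1)** $WD=D^*W$ on $I$, and $\langle Df,h\rangle=\langle f,Dh\rangle$ on $\mathcal P$;
* **(B2)** $\mathcal P$ has a basis of eigenvectors of $D$, and each eigenvalue has finite multiplicity.

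This covers the usual setting, up to transposition. If the matrix orthogonal polynomials satisfy $DP_n=P_n\Lambda_n$ with $D$ symmetric, then $D$ is diagonalizable on $\mathcal P$. The multiplicities are finite whenever $\det A_m\not\equiv0$, and in particular under the positivity assumption of [8].

Finite multiplicity cannot be dropped. Without it, the direct sum of a classical weight and an arbitrary weight would qualify.

We do not require $D$ to preserve degrees. The class is therefore invariant under $W\mapsto U^\sharp WU$ for *unimodular* $U$, meaning that $U$ and $U^{-1}$ are both polynomial.

The classification uses three ingredients.

**Classical weights.** These are $y^\alpha(1-y)^\beta$ on $(0,1)$, $y^\alpha e^{-cy}$ on $(0,\infty)$, and $e^{-cy^2+dy}$ on $\mathbb R$, with $\alpha,\beta>-1$, $c>0$ and $d\in\mathbb R$.

**Hypergeometric weights.** Let
$$0<\alpha,\beta<1,\qquad |\alpha-\beta|<\gamma<\min(\alpha+\beta,\,2-\alpha-\beta).\tag{1.2}$$
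Take traceless $2\times2$ matrices $B_0,B_1$ with $B_0^2=\alpha^2/4$, $B_1^2=\beta^2/4$ and $(B_0+B_1)^2=\gamma^2/4$. The Gauss hypergeometric system
$$\Phi'=\Phi\Big(\frac{B_0}{y}+\frac{B_1}{y-1}\Big)$$
has a fundamental matrix $\Phi$ with unitary monodromy (Lemma 2). We call $\Phi^\sharp\Phi$ a hypergeometric weight on $(0,1)$.

**Foldings.** A folding $p:\tilde I\to \bar I$ is one of the following maps:

* $p(y)=y$, with $\tilde I=I$;
* $p(y)=y^2$, with $\tilde I=\mathbb R$ and $I=(0,\infty)$;
* $p(y)=\frac12\big(1\pm \mathsf T_k(2y-1)\big)$, with $\mathsf T_k$ the Chebyshev polynomial and $\tilde I=I=(0,1)$.

If $\deg p=k$ and $\tilde W$ is a weight of size $n$ on $\tilde I$, define a weight of size $kn$ on $I$ by
$$(p_*\tilde W)(x)=\sum_{p(y)=x}\big(y^{i+j}\big)_{i,j=0}^{k-1}\otimes\frac{\tilde W(y)}{|p'(y)|}.$$

These constructions have appeared before as examples. Weights with hypergeometric entries arise from the doubly infinite associated Jacobi matrices of Grünbaum and Haine [14]; see also [10]. Folding is the construction of Durán and Van Assche [13], and the folded Gaussian appears in Bertola [2]. The new result is that the following list is complete.

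### 1.3. Results

**Theorem.** *A weight $W$ is a Bochner–Krall weight if and only if*
$$W=U^\sharp\,\big(p_{1*}W_1\oplus\dots\oplus p_{s*}W_s\big)\,U,$$
*where $U$ is unimodular, the $p_j$ are foldings, and each $W_j$ is of one of two types:*

* **(A)** *$W_j=wR$, where $w$ is a classical weight on $\tilde I$ and $R$ is a matrix polynomial, positive definite on $\tilde I$, whose determinant has no zeros in $\mathbb C\setminus\partial\tilde I$;*
* **(B)** *$W_j$ is a hypergeometric weight.*

**Corollary 1.** *Every Bochner–Krall weight is a Christoffel transform $T^\sharp W_0T$. Here $T$ is a matrix polynomial with $\det T\ne0$ off $\partial I$, and $W_0$ is a direct sum of foldings of classical and hypergeometric weights. The orthogonal polynomials of every such $W_0$ are eigenfunctions of a symmetric second-order operator with positive leading coefficient.*

**Corollary 2.** *The Bochner–Krall weights on $\mathbb R$ are exactly the weights $U^\sharp\operatorname{diag}(e^{-c_jx^2+d_jx})\,U$ with $U$ unimodular.*

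The next corollary settles the question for positive perturbations of a classical weight with nonsingular leading coefficient, the main setting of [1].

**Corollary 3.** *Let $w$ be classical. Let $R$ be a matrix polynomial with nonsingular leading coefficient, positive definite on $I$. The orthogonal polynomials of $wR$ are eigenfunctions of an operator satisfying (B1) and (B2) if and only if every zero of $\det R$ lies in $\partial I$.*

Thus (1.1) holds on $\mathbb R$ without fullness and in every order. On the other two intervals it fails, already for $N=m=2$:

* A folded Gaussian with $d\neq0$ involves $e^{\pm d\sqrt x}$.
* Continuation around $0$ and $1$ multiplies a hypergeometric weight on the right by $\Phi^{-1}M_0^2\Phi$ and $\Phi^{-1}M_1^2\Phi$, where $M_0,M_1$ are the monodromy matrices. For $\alpha,\beta\ne\frac12$ these factors do not commute, whereas for (1.1) they do. These weights are also absent from the list in the arXiv version of [7], whose members are scalar multiples of rational matrices.

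The theorem classifies weights. It does not determine the least order of $D$, the admissible point masses, or the matrices $U$ for which $D$ can be chosen to preserve degrees. For $N=1$ it gives another proof that the density is classical, which is part of [9].

**Outline.** An operator satisfying (B2) has index zero on polynomials. In §3 we show that each end of $I$ accounts for at least half of the singularities that this index allows, so there are no others. In §4 the resulting equality forces a quadratic relation on the monodromy of the matrix functions commuting with $D$. In §5 this relation yields the list. The converse is proved in §6.

## 2. Tools

Write $\mathcal O_c$, $\widehat{\mathcal O}_c$ and $K_c$ for the holomorphic germs, formal power series and meromorphic germs at $c$. Let $\mathcal E_\tau$ be the space of entire functions with $|f(x)|\le Ce^{C|x|^\tau}$ for some $C$. The index of a map is $\dim\ker-\dim\operatorname{coker}$.

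### 2.1. Index formulas

Let $\mathfrak D=\mathbb C[x]\langle\partial\rangle$, and let $L\in M_N(\mathfrak D)$ have finite-dimensional kernel on $\mathcal P$. Then $L$ is invertible over the skew field of fractions of $\mathfrak D$. Otherwise $LE=0$ for a nonzero column $E\in\mathfrak D^N$, and $L$ would kill the infinite-dimensional space $E\,\mathbb C[x]$.

Hence $\mathcal M=\mathfrak D^{1\times N}/\mathfrak D^{1\times N}L$ is holonomic. The Jacobson normal form gives
$$L=U_1\operatorname{diag}(1,\dots,1,\ell)\,U_2,\tag{2.1}$$
where $\ell\in\mathfrak D$ is nonzero and $U_1,U_2$ are invertible matrix differential operators over $\mathbb C(x)$. We use these invariants:

* $M$ is the order of $\ell$.
* $\operatorname{Irr}_c\ge0$ is its irregularity at $c$. It vanishes exactly when all solutions have moderate growth at $c$.
* The slopes $\kappa_1,\dots,\kappa_M\geq 0$ are the degrees in $x$ of the exponential factors $q$ of the formal solutions $e^{q}(\cdots)$ at infinity. The factor $q=0$ has slope $0$, and $\operatorname{Irr}_\infty=\sum\kappa_i$.
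* $m_c\ge0$ is the multiplicity of the fibre over $c\in\mathbb C$ in the characteristic cycle of $\mathcal M$. For $N=1$ it is the order of vanishing of the leading coefficient.

The index theorems of Kashiwara, Malgrange and Ramis [17, 18, 20] state that
$$\operatorname{ind}(L,\mathcal O_c^N)=M-m_c,\qquad \operatorname{ind}(L,\widehat{\mathcal O}_c^N)=M-m_c+\operatorname{Irr}_c,\tag{2.2}$$
$$\operatorname{ind}(L,\mathcal P)=M-\sum_c m_c-\operatorname{Irr}_\infty,\tag{2.3}$$
$$\operatorname{ind}\big(L,(\mathcal E_\tau/\mathbb C[x])^N\big)=\sum_{\kappa_i<\tau}\kappa_i\qquad(\tau>0\text{ not a slope}).\tag{2.4}$$
The matrix statements follow from the scalar ones. Indeed, both sides are additive in exact sequences, and $\mathcal M$ differs from $\mathfrak D/\mathfrak D\ell$ only by composition factors $\mathfrak D/\mathfrak D(x-c)$.

We also use three standard facts [18, 19].

* If $m_c=0$, then $\mathcal M$ is a nonsingular connection near $c$. All solutions are then holomorphic at $c$, and $L$ maps $\mathcal O_c^N$ onto itself.
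* The operator $L^*$ defines the conjugate dual of $\mathcal M$. It has the same invariants, with $c$ replaced by $\bar c$.
* Along any given ray, every formal solution is the asymptotic expansion, with all derivatives, of a true solution (Hukuhara–Turrittin).

### 2.2. Hermitian polynomial matrices

Part (a) below is Hermite reduction over a polynomial ring; compare [11].

**Lemma 1.** *Let $R=R^\sharp$ be an $n\times n$ polynomial matrix, positive definite at all but finitely many points of $I$.*

*(a) After a unimodular congruence, the degrees $\delta_i=\deg R_{ii}$ are nondecreasing, $\deg R_{ij}<\min(\delta_i,\delta_j)$ for $i\ne j$, and $\deg(R^{-1})_{nn}=-\delta_n$.*

*(b) If $\det R$ has no real zero outside $\bar I$, then $R=X^\sharp\operatorname{diag}(r_j)X$. Here $X$ is polynomial, and each $r_j$ divides $\sigma$ and is positive on $I$.*

*Proof.* (a) The form $v^\sharp Rv$ has no nonzero isotropic vector over $\mathbb C(x)$. Choose a nonzero $v_1\in\mathbb C[x]^n$ whose norm has least degree. It is primitive. Project the lattice onto $v_1^\perp$ and repeat. Degrees are bounded below on each projected lattice, because its Gram matrix has a common denominator.

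Lifting gives a basis $v_1,\dots,v_n$. By subtracting polynomial multiples of earlier vectors, we make all Gram–Schmidt coefficients $O(1/x)$. In this basis $R=Q^\sharp\operatorname{diag}(d_i)Q$, with $Q=1+O(1/x)$ upper unitriangular.

At stage $i$ the projection of $v_{i+1}$ has norm $d_{i+1}+O(x^{-2})d_i$. Minimality therefore gives $\deg d_{i+1}\ge\deg d_i$. The assertions follow, with $\delta_i=\deg d_i$ and $(R^{-1})_{nn}=1/d_n$.

(b) Suppose that $R(z)v=0$ for a constant $v\ne0$, and that $(x-z)(x-\bar z)$ divides $v^*R(x)v$. Complete $v$ to a constant basis and replace it by $v/(x-z)$. This gives $R=X^\sharp R_1X$, with $X$ and $R_1$ polynomial and $\deg\det R_1<\deg\det R$.

This step is possible at every nonreal zero of $\det R$. By positivity it is possible at every zero in $I$. At $z\in\partial I$ it is possible unless $R'(z)$ is definite on $\ker R(z)$, in which case $R^{-1}$ has at most a simple pole at $z$. After finitely many steps we may thus assume that $\sigma R^{-1}$ is polynomial.

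Now apply (a). If $R_{11}$ or $(\sigma R^{-1})_{nn}$ is constant, a unimodular congruence splits off a $1\times1$ block, and we use induction. Otherwise $1\le\delta_1\le\delta_n\le\deg\sigma-1$. Then $I=(0,1)$ and $R=(1-x)R(0)+xR(1)$, and a constant congruence diagonalizes the two semidefinite matrices $R(0)$ and $R(1)$. The diagonal entries divide $\sigma$ because $\sigma R^{-1}$ is polynomial. ∎

### 2.3. The models

**Lemma 2.** *Hypergeometric weights exist for all parameters (1.2). Every irreducible pair in $SU(2)$ is the monodromy $\Phi\mapsto M_0\Phi,\ M_1\Phi$ of one of them. Each satisfies $\Phi^\sharp\Phi\ge c\,y(1-y)$ for some $c>0$, and satisfies (B1) and (B2) with*
$$D=y(1-y)\partial^2+\big(1+2B_0-2y(1+B_0+B_1)\big)\partial-(B_0+B_1)-\tfrac{\gamma^2}4 .$$

*Proof.* The monodromy lies in $SL_2$. The traces of $M_0$, $M_1$ and $M_0M_1$ are $2\cos\pi\alpha$, $2\cos\pi\beta$ and $2\cos\pi\gamma$. These three traces detect irreducibility and determine an irreducible pair up to conjugacy. By the spherical triangle inequalities, (1.2) describes exactly the traces of irreducible pairs in $SU(2)$. This proves the first two claims.

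Since $\alpha\notin\mathbb Z$, near $0$ we have $\Phi=y^{\alpha J/2}\Psi$, with $\Psi$ holomorphic and invertible and $J^2=1$. As $M_0=e^{\pi i\alpha J}$ is unitary, $J$ is Hermitian. The same holds at $1$, and the lower bound follows.

Substituting $\Phi^{-1}\partial\Phi=\partial+B_0/y+B_1/(y-1)$ gives
$$D=\Phi^{-1}\Big(\partial\, y(1-y)\,\partial-\frac{\alpha^2}{4y}-\frac{\beta^2}{4(1-y)}\Big)\Phi .$$
So $D$ is formally symmetric. For polynomials $f,h$, the boundary term at $0$ is
$$y(1-y)\big[(\Psi h)^*y^{\alpha J}(\Psi f)'-((\Psi h)')^*y^{\alpha J}\Psi f\big]=O(y^{1-\alpha}).$$
The term at $1$ vanishes likewise, which proves (B1). Since $D$ does not raise degrees and has nonsingular leading coefficient, (B2) follows. ∎

**Lemma 3.** *If $\tilde W$ satisfies (B1) and (B2) without masses, then so does $p_*\tilde W$, with an operator of the same order. If the first operator does not raise degrees, neither does the second.*

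*Proof.* Identify $f=(f_0,\dots,f_{k-1})\in\mathbb C[x]^{kn}$ with $\sum y^if_i(p(y))\in\mathbb C[y]^n$. This is an isometry, also on smooth functions compactly supported in $I$. It takes degree $<j$ to degree $<kj$.

An operator of order $m$ in $y$ is killed by $(\operatorname{ad}p(y))^{m+1}=(\operatorname{ad}x)^{m+1}$. It is therefore a differential operator in $x$ with polynomial coefficients. Its leading coefficient is multiplication by $p'(y)^m$ times the original one. ∎

## 3. The index count

In §§3–5 we assume (B1) and (B2). Let $\rho\in\{0,1,2\}$ be the number of infinite ends of $I$, and put $\Omega=\mathbb C\setminus\partial I$. In the scalar case, bounds on the vanishing of the leading coefficient play a related role; see [9, 16].

Call $L$ *admissible* if it is a nonzero real polynomial in $D$ and kills all constant vectors. By (B2), admissible operators exist, have finite-dimensional kernel on $\mathcal P$, and have index $0$ there. The polynomial may be replaced by any nonzero real polynomial multiple, so

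$$\text{every finite-dimensional $\mathbb C[D]$-module is killed by some admissible $L$.}\tag{3.1}$$

Fix an admissible $L$.

**Symmetry on smooth functions.** *The operator $D$, and hence $L$, is symmetric on the space of $f\in C^\infty(\mathbb R)^N$ for which all $x^if^{(j)}$ lie in $L^2(\operatorname{tr}\mu)$.*

Indeed, $\mu Df-D^*(\mu f)=\sum_j \Theta_jf^{(j)}$, where the $\Theta_j$ are distributions supported on $\partial I$. By cutting off at infinity, we see that $\langle Df,h\rangle-\langle f,Dh\rangle$ depends only on finite jets of $f$ and $h$ on $\partial I$. These jets can be interpolated by polynomials, so the difference is zero.

**Two spaces of matrix functions.** On an open subinterval $J\subset I$, consider the spaces of smooth matrix functions
$$\mathcal C=\{G: GD=DG\},\qquad \mathcal W=\{H: HD=D^*H\}=W\mathcal C .$$
Since $L$ kills constants, the columns of $G$ solve $Lf=0$ and the columns of $H$ solve $L^*f=0$. Thus $\mathcal C$ and $\mathcal W$ are the solution spaces of linear systems of finite rank over $\mathbb C(x)$.

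For now we take $J$ to avoid the finitely many singular points of these systems and of the factors in (2.1). Let $S$ and $S^*$ be the solution spaces of $L$ and $L^*$ on $J$. Both have dimension $M$, and $S^*=WS$.

The algebra $\mathcal C$ is closed under the pointwise adjoint $G^\dagger=W^{-1}G^*W$, so it is a finite-dimensional $C^*$-algebra. Since $G^\dagger G$ satisfies a polynomial equation with constant coefficients, the operator norm of $G(x)$ for the inner product $W(x)$ is bounded on $J$. Hence
$$\|H(x)\|\le C_H\|W(x)\|\qquad(H\in\mathcal W).\tag{3.2}$$

**The bracket.** Let $\chi$ be smooth, equal to $1$ near the left end of $J$ and to $0$ near the right end. For $f,h\in S$ put
$$[f,h]=\int_J h^*W\,L(\chi f)\,dx .$$
By Lagrange's identity, this is the constant value of $\{h^\sharp W,f\}$, where $\{\cdot,\cdot\}$ is a bilinear differential expression with polynomial coefficients. The bracket is skew-Hermitian, and $[Gf,h]=[f,G^\dagger h]$ for $G\in\mathcal C$.

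It is also nondegenerate. If $[f,S]=0$, then the compactly supported function $L(\chi f)$ is orthogonal to $S^*$. By (2.1) and variation of constants, it equals $L\psi$ with $\psi$ compactly supported in $J$. The solution $\chi f-\psi$ vanishes near the right end, hence everywhere. So $f=0$.

**Lemma 4 (finite ends).** *Let $a\in\partial I$. The solutions that are smooth up to $a$ form an isotropic subspace of $S$, and*
$$m_a\ge M/2+\operatorname{Irr}_a.$$

*Proof.* Take $J$ adjacent to $a$, and extend two such solutions $f,h$ smoothly across $a$. Choose cutoffs $\chi_1,\chi_2$ supported near $a$, with $\chi_1=1$ near $a$ and $\chi_2=1$ near $\operatorname{supp}\chi_1$. Then
$$\pm[f,h]=\langle L(\chi_1f),\chi_2h\rangle=\langle\chi_1f,L(\chi_2h)\rangle=0 .$$
Every formal power series solution is the Taylor series of such a solution. So the kernel of $L$ on $\widehat{\mathcal O}_a^N$ has dimension at most $M/2$. Now apply (2.2). ∎

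**Lemma 5 (decay).** *If $\rho>0$, then no exponential factor of $\mathcal W$ at infinity is zero, and $W=O(e^{-c|x|^\rho})$ at infinity for some $c>0$.*

*Proof.* Let $q=\sum c_\kappa x^\kappa$ be an exponential factor, with the $\kappa$ positive rationals. Each ray $\arg x=\theta$ with $\theta\in(2\pi/\rho)\mathbb Z$ lies over an infinite end of $I$. On that end some $H\in\mathcal W$ has size comparable to $e^{\operatorname{Re}q}|x|^b$. By (3.2), $H$ has finite moments. So $\operatorname{Re}q\to-\infty$ on each of these rays.

Let $\kappa$ be the largest exponent for which $\operatorname{Re}(c_\kappa e^{i\kappa\theta})\ne0$ for one of these $\theta$. If $\kappa\notin\rho\mathbb Z$, these numbers average to zero over $\theta$. One of them is then positive, a contradiction.

Hence $\kappa\in\rho\mathbb Z$, and the numbers are all equal and negative. Thus $\operatorname{Re}q\le-c|x|^\rho$ far out on every ray. This holds for every $q$, and $W\in\mathcal W$. ∎

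**Lemma 6 (infinite ends).** *If $\rho>0$, then every nonzero slope of $L$ is at least $\rho$, and at least $M/2$ slopes are nonzero.*

*Proof.* Let $\tau\in(0,\rho)$ not be a slope, and let $f\in\mathcal E_\tau^N$ satisfy $Lf\in\mathcal P$. Take an orthogonal eigenbasis $(f_j)$ of $\mathcal P$, with $Lf_j=\lambda_jf_j$. Only finitely many $\lambda_j$ are zero.

By Lemma 5, symmetry applies to $f$. So $\lambda_j\langle f,f_j\rangle=\langle Lf,f_j\rangle=0$ for all but finitely many $j$. Polynomials are dense in $L^2(\mu)$, because $\mu$ has an exponential moment. Hence $f$ is a polynomial.

Thus $L$ is injective on $(\mathcal E_\tau/\mathbb C[x])^N$. By (2.4) there is no slope in $(0,\tau)$, which proves the first claim.

For the second claim, consider the Picard–Vessiot field generated over $\mathbb C(x)$ by $S$, $S^*$, $\mathcal C$ and $\mathcal W$. Embed it in the field of formal solutions at infinity [19, Chapters 1 and 3]. The four spaces become graded by exponential factors, compatibly with products.

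Let $S_0\subset S$ be the part with factor $0$. Let $S^*_{\ne0}\subset S^*$ be the sum of the parts with nonzero factors. By Lemma 5,
$$\mathcal W\,S_0\subset S^*_{\ne0}.\tag{3.3}$$
Multiplication by $W$ is injective, so $\dim S_0\le M-\dim S_0$. ∎

**Proposition 7.** *The following hold for every admissible $L$.*

*(a) $m_c=0$ for $c\in\Omega$, and $\operatorname{Irr}_a=0$ for $a\in\partial I$.*

*(b) For $a\in\partial I$, the operator $L$ maps $\mathcal O_a^N$ onto itself. The space $S_a$ of solutions holomorphic at $a$ satisfies $S_a^\perp=S_a$.*

*(c) The elements of $\mathcal C$ and $\mathcal W$ continue analytically along all paths in $\Omega$, with moderate growth at $\partial I$. No branch of $\det W$ vanishes in $\Omega$.*

*(d) The elements of $\mathcal C$ have moderate growth at infinity. If $\rho=0$, so do those of $\mathcal W$. If $\rho>0$, all exponential factors of $\mathcal W$ have degree $\rho$.*

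*Proof.* There are $2-\rho$ finite ends. By (2.3) and Lemmas 4 and 6,
$$M=\sum_cm_c+\operatorname{Irr}_\infty\ \ge\ (2-\rho)\frac M2+\sum_{a\in\partial I}\operatorname{Irr}_a+\sum_{c\in\Omega}m_c+\rho\frac M2 .$$
So every inequality used is an equality. This gives (a), together with $m_a=M/2$ and $\operatorname{Irr}_\infty=\rho M/2$.

On $\mathcal O_a^N$ the index is $M/2$, and the kernel is isotropic. This gives (b).

The first sentence of (c) follows from (a), applied to columns. For the second, take a branch of $W$ at $c\in\Omega$. The space $\Lambda=W^{-1}\mathcal O_c^N$ is $D$-invariant and contains $\mathcal O_c^N$ with finite codimension. By (3.1), choose an admissible $L$ with $L\Lambda\subset\mathcal O_c^N=L\mathcal O_c^N$. Each element of $\Lambda$ is then a holomorphic germ plus a solution, so it is holomorphic. Hence $\det W(c)\ne0$.

If $\rho=0$, then (d) follows from $\operatorname{Irr}_\infty=0$. If $\rho>0$, exactly $M/2$ slopes are nonzero, and they all equal $\rho$. This gives the claim on $\mathcal W$, and also $WS_0=S^*_{\neq0}$. Applying (3.3) to $WG$ gives $GS_0\subset S_0$ for every $G\in\mathcal C$. Constant vectors lie in $S_0$, so all columns of $G$ do. Hence the system for $\mathcal C$ is regular singular at infinity. ∎

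From now on we take $J=I$.

## 4. Monodromy at an endpoint

Fix $a\in\partial I$. Continuation once around $a$ gives an operator $\Gamma$ on $S$ and an automorphism $\varphi$ of $\mathcal C$. It takes $W$ to $Wg$ for an invertible $g\in\mathcal C$.

The algebra $\mathcal C$ acts faithfully on $S$, because $S$ contains the constants, and $\varphi(G)=\Gamma G\Gamma^{-1}$. We also write $\dagger$ for the adjoint with respect to the bracket.

Continue the constant $\{h^\sharp W,f\}$ around $a$. The function $h^\sharp$ becomes $(\Gamma^{-1}h)^\sharp$, so $[f,h]=[g\Gamma f,\Gamma^{-1}h]$. Moreover $\Gamma=1$ on $S_a=S_a^\perp$. Therefore
$$\Gamma^\dagger=g\Gamma,\qquad (\Gamma^\dagger-1)S\subset S_a,\qquad(\Gamma-1)(\Gamma^\dagger-1)=0.\tag{4.1}$$

**Lemma 8.** *The map $\varphi$ preserves $\dagger$ and acts as an involution on the minimal central projections of $\mathcal C$. Let $e$ be such a projection.*

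*(a) If $e'=\varphi(e)\ne e$, then $g=-1$ and $\varphi^2=1$ on $(e+e')\mathcal C$.*

*(b) If $\varphi(e)=e$, there is a unitary $u$ in $e\mathcal C\cong M_r(\mathbb C)$ such that, on this block,*
$$\varphi(G)=uGu^{-1},\qquad g=u^{-2},\qquad u+u^{-1}\text{ is scalar.}$$

*Proof.* The spaces $eS$ are mutually orthogonal. Since $\Gamma$ maps $eS$ to $\varphi(e)S$, its adjoint maps $\varphi(e)S$ to $eS$. But $g\Gamma$ maps $\varphi(e)S$ to $\varphi^2(e)S$. Hence $\varphi^2(e)=e$.

(a) On $eS\oplus e'S$ we have $\Gamma g\Gamma+1=(1+g)\Gamma$. The left side preserves the two summands and the right side exchanges them, so both sides vanish. Thus $g=-1$, $\Gamma^2=1$ and $\Gamma^\dagger=-\Gamma^{-1}$. The last identity shows that $\varphi$ preserves $\dagger$ on this block.

(b) Write $eS=S_1\otimes\mathbb C^r$, with $e\mathcal C=1\otimes M_r(\mathbb C)$ carrying its usual adjoint. The commutant $\operatorname{End}(S_1)\otimes1$ is stable under $\dagger$. Automorphisms of $M_r(\mathbb C)$ are inner, so $\Gamma=\Gamma_1\otimes u$ with both factors invertible.

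The first identity in (4.1) reads $\Gamma_1^\dagger\otimes u^*=\Gamma_1\otimes gu$. After moving a scalar between the factors, we have $\Gamma_1^\dagger=\Gamma_1$ and $gu=u^*$. The last identity in (4.1) becomes
$$\Gamma_1^2\otimes uu^*-\Gamma_1\otimes(u+u^*)+1=0 .$$

If $\Gamma_1$ is scalar, normalize it to $1$. Then $(u-1)(u-1)^*=0$, so $u=1$.

Otherwise, the trace over $\mathbb C^r$ gives $\Gamma_1^2=t\Gamma_1-d$ for scalars $t,d$. Since $1$ and $\Gamma_1$ are independent, $d\,uu^*=1$ and $t\,uu^*=u+u^*$. Rescaling $u$ by a positive number makes it unitary, and the claims follow. ∎

The next two lemmas will show that certain rational changes of basis have no poles.

**Lemma 9.** *If $G\in\mathcal C$ and $\varphi(G)=G$, then $G$ is holomorphic at $a$.*

*Proof.* By moderate growth, $G$ is meromorphic at $a$. The space $\Lambda=\{f\in\mathcal O_a^N:Gf\in\mathcal O_a^N\}$ is $D$-invariant and has finite codimension in $\mathcal O_a^N$. By (3.1), some admissible $L$ maps $\mathcal O_a^N$ into $\Lambda$. By Proposition 7(b), $\Lambda=\mathcal O_a^N$. ∎

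**Lemma 10.** *Let $\pi=e+e'$ in case (a) of Lemma 8, or let $\pi=e$ in case (b) with $r=2$ and $u$ nonscalar. If $f\in\pi K_a^N$ and $f^*Wf$ is integrable near $a$, then $f$ is holomorphic at $a$.*

*Proof.* In the second case the eigenvalues of $u$ are nonreal and mutually inverse. So in both cases $g-1$ is invertible in $\pi\mathcal C$. Its inverse and $\pi$ are holomorphic at $a$, by Lemma 9.

In the first case let $G=e-e'$. In the second let $G\in e\mathcal C$ be a unitary exchanging the eigenlines of $u$. Then $g\varphi(G)=G$, so $H=WG$ is meromorphic at $a$. It is injective on $\pi K_a^N$, and $HD=D^*H$. Hence
$$\Lambda=\{f\in\pi K_a^N: Hf\in\mathcal O_a^N\}$$
is a finitely generated, $D$-invariant $\mathcal O_a$-module.

Suppose that $f\in\pi K_a^N$ and $f^*Wf$ is integrable. Since $G$ is bounded in the $W$-norm, the Cauchy–Schwarz inequality shows that $Hf$ is integrable. Being meromorphic, $Hf$ is holomorphic. Thus $f\in\Lambda$. In particular $\pi\mathcal O_a^N\subset\Lambda$, with finite codimension.

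Choose an admissible $L$ with $L\Lambda\subset\pi\mathcal O_a^N=L\pi\mathcal O_a^N$. Then $f=f_0+f_1$, where $f_0$ is holomorphic and $f_1\in\pi S$ is meromorphic. As $\Gamma f_1=f_1$, (4.1) gives $(g-1)f_1\in S_a$. So $f_1$ is holomorphic. ∎

## 5. Proof of necessity

### Step 1. Splitting

Consider the elements of $\mathcal C$ fixed by the monodromy at every point of $\partial I$. They form a $\dagger$-subalgebra. By Proposition 7 and Lemma 9, they are entire and of moderate growth, so they are polynomial matrices.

If this subalgebra is not $\mathbb C$, it contains a nontrivial self-adjoint projection. The image and kernel of this projection in $\mathcal P$ are free $\mathbb C[x]$-modules. They are $D$-invariant and pointwise $W$-orthogonal. A unimodular change of basis therefore makes $W$ and $D$ block diagonal. Each block satisfies (B1) and (B2), with the compressed masses.

By induction on $N$, we may assume:

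$$\text{the only monodromy-invariant elements of $\mathcal C$ are scalars.}\tag{5.1}$$

### Step 2. Unfolding

By (5.1), the involutions of Lemma 8 generate a transitive action on the minimal central projections $e_1,\dots,e_k$.

Suppose first that $I=(0,1)$ and that neither involution has a fixed point. Then $g=-1$ at both ends, so $R=\sqrt{x(1-x)}\,W$ is rational, with poles at most at $0$ and $1$. By integrability, $R$ is polynomial. By Proposition 7(c), $W$ is of type (A), and we are done.

In the remaining cases the action is the monodromy action on the sheets of a folding $p$ of degree $k$:

* If $I=\mathbb R$, then $k=1$.
* If $I=(0,\infty)$, then $k\le2$.
* If $I=(0,1)$, the $e_i$ form a chain whose neighbours are exchanged alternately by the two involutions. The sheets of a Chebyshev folding, with the appropriate sign, form the same chain.

Let $\Sigma=p^{-1}(\partial I)$. It consists of $\partial\tilde I$, where $p'\ne0$, and the critical points of $p$. The critical points are simple and cut $\tilde I$ into $k$ subintervals. On the $i$-th subinterval put
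$$e(y)=e_i(p(y)),\qquad V(y)=|p'(y)|\,W(p(y))\,e(y).$$

A half-turn around a critical point is a full turn in $x$, and it changes the sign of $p'$. By Lemma 8(a), the pieces of $V$ are therefore continuations of one another, and $V$ is meromorphic at the critical points. Likewise $e(y)$ is a rational function with poles only in $\Sigma$. We have $V=e^\sharp Ve$ and
$$W(x)=\sum_{p(y)=x}V(y)/|p'(y)|.\tag{5.2}$$
The terms are positive semidefinite, so $V$ is integrable on $\tilde I$.

In the same way, the algebras $e_i\mathcal C$ continue into one algebra $\tilde{\mathcal C}\cong M_r(\mathbb C)$ of functions of $y$. Its elements satisfy $G^\sharp V=VG^\dagger$. Only the points of $\partial\tilde I$ give monodromy, and there
$$G\mapsto uGu^{-1},\qquad V\mapsto Vu^{-2},$$
with $u$ as in Lemma 8(b).

An element of $\tilde{\mathcal C}$ commuting with these unitaries is single-valued in $y$. Its sum over the sheets is an invariant element of $\mathcal C$, hence a scalar. So the unitaries act irreducibly on $\mathbb C^r$.

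There are at most two of them, and each is a linear combination of $1$ and an involution. Irreducible representations of the infinite dihedral group have dimension at most two. Thus one of the following holds:

* $r=1$;
* $r=2$, $\tilde I=(0,1)$, and $(u_0,u_1)$ is an irreducible pair in $SU(2)$.

Let $n$ be the rank of $e(y)$. In Steps 3 and 4 we find a factorization
$$V=F^\sharp\tilde WF,\qquad F=Fe\ \text{ a polynomial $n\times N$ matrix}.\tag{5.3}$$

### Step 3. The case $r=1$

The conditions $H\in\mathcal W$ and $H=He_1$ form a linear differential system over $\mathbb C(y)$. Its solution space is the line spanned by $We_1$. Hence $V$ is a scalar function $w$ times a rational matrix, and $w'/w$ is rational. We may take $w$ to be a nonzero diagonal entry of $V$, so that $w'/w$ is real.

The function $w$ is locally meromorphic off $\partial\tilde I$ and has moderate growth at $\partial\tilde I$. By Proposition 7(d) and Lemma 5, its exponential factor at infinity is trivial if $\rho=0$. Otherwise it is decaying and has degree $k\rho$ in $y$, which is the number of infinite ends of $\tilde I$.

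So $w$ is a classical weight times a rational function. After absorbing the rational factor, we may take $w$ classical, with endpoint exponents in $(-1,0]$.

Let the rows of $F$ be a basis of the module of polynomial rows $v$ with $ve=v$. This module is saturated. So $F$ has rank $n$ at every point and has a polynomial right inverse $F^+$. Then (5.3) holds with
$$\tilde W=(F^+)^\sharp VF^+=wR.$$
Here $R$ is rational with poles only in $\Sigma$. By local integrability and the choice of exponents, $R$ is polynomial.

### Step 4. The case $r=2$

By Lemma 2, choose $\Phi$ with monodromy matrices $u_0^{-1},u_1^{-1}$. Let $G_{ij}\in\tilde{\mathcal C}$ correspond to the matrix units $E_{ij}$. On $N\times2$ matrices consider the map
$$Z\longmapsto\tfrac12\sum_{i,j}G_{ij}\,Z\,\Phi^{-1}E_{ji}\Phi .$$
It is a projection onto the space of $Z$ satisfying
$$G_{ij}Z=Z\,\Phi^{-1}E_{ij}\Phi\quad\text{for all }i,j.\tag{5.4}$$
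The tensor $\sum E_{ij}\otimes E_{ji}$ is invariant under simultaneous conjugation, so the projection is single-valued. It has moderate growth, so it is rational, with poles only in $\Sigma$.

Let $Z_1,\dots,Z_{n/2}$ be a basis of the module of polynomial solutions of (5.4). Off $\Sigma$, the columns of $Z=(Z_1,\dots,Z_{n/2})$ form a basis of the image of $e(y)$. So $e=ZF_0$, where $F_0=F_0e$ is rational with poles only in $\Sigma$.

By (5.4) and $G^\sharp V=VG^\dagger$, the matrix $(Z_i\Phi^{-1})^\sharp V(Z_j\Phi^{-1})$ commutes with $M_2(\mathbb C)$. It is thus a scalar $R_{ij}$, and
$$Z^\sharp VZ=R\otimes\Phi^\sharp\Phi .$$
Around $0$ or $1$, both $Z_i^\sharp VZ_j$ and $\Phi^\sharp\Phi$ are multiplied on the right by $\Phi^{-1}u^{-2}\Phi$. So $R$ is single-valued, hence rational, with poles only in $\Sigma$.

The matrix $R$ is positive definite on $\tilde I\setminus\Sigma$. It is invertible off $\Sigma$, because $W$ is invertible there and $We=e^\sharp W$.

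Clear the poles of $R$ by the square of a real polynomial with zeros in $\Sigma$, and apply Lemma 1(b). Since $V=F_0^\sharp(R\otimes\Phi^\sharp\Phi)F_0$, this gives
$$V=\sum_{j=1}^{n/2}r_j\,X_j^\sharp\Phi^\sharp\Phi X_j .$$
Here $r_j$ divides $y(1-y)$, and $X_j=X_je$ is a rational $2\times N$ matrix with poles only in $\Sigma$.

The monodromy of $\sqrt{r_j}\,\Phi$ is $(\pm u_0^{-1},\pm u_1^{-1})$, again an irreducible pair in $SU(2)$. Let $\Phi_j$ realize this pair as in Lemma 2. Then $F_j=\Phi_j^{-1}\sqrt{r_j}\,\Phi X_j$ is rational with poles only in $\Sigma\subset[0,1]$, and
$$V=\sum_jF_j^\sharp\Phi_j^\sharp\Phi_jF_j.$$
Since $V$ is integrable and $\Phi_j^\sharp\Phi_j\ge c\,y(1-y)$, the $F_j$ have no poles. Stacking them gives (5.3), with $\tilde W=\bigoplus\Phi_j^\sharp\Phi_j$.

### Step 5. Unimodularity

Write $F(y)=\sum_{i<k}y^iU_i(p(y))$ with $U_i$ polynomial. Stack the $U_i$ into a matrix $U$, which is square because $kn=N$. By (5.2) and (5.3),
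$$W=U^\sharp(p_*\tilde W)\,U.$$
All factors continue analytically in $\Omega$. By Proposition 7(c), $\det U$ has no zeros in $\Omega$, and $\det\tilde W$ has no zeros off $\Sigma$.

Let $a\in\partial I$. The map $f\mapsto F(y)f(p(y))$ is a bijection
$$K_a^N\longrightarrow\bigoplus_{p(b)=a}K_b^n .$$
The matrix $U(a)$ is invertible exactly when this map takes $\mathcal O_a^N$ onto $\bigoplus\mathcal O_b^n$.

The summand $K_b^n$ corresponds to $\pi K_a^N$, where $\pi$ is the sum of the $e_i$ whose sheets meet at $b$. By Lemma 9, $\pi$ is holomorphic at $a$. So it suffices to show that $\pi\mathcal O_a^N$ maps onto $\mathcal O_b^n$ for each $b$.

* If $b\in\partial\tilde I$ and $r=1$, this holds because $p'(b)\ne0$ and $F(b)$ has rank $n$.
* Otherwise Lemma 10 applies to $\pi$. Every element of $K_b^n$ that is locally square integrable for $\tilde W$ then comes from a holomorphic $f$. This includes all of $\mathcal O_b^n$.

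Hence $U$ is unimodular.

Finally, let $r=1$ and let $b$ be a critical point of $p$. The second case shows that every locally square integrable element of $K_b^n$ is holomorphic. If $R(b)v=0$ with $v\ne0$, then by positivity $v^*Rv$ has a zero of order at least two at $b$. The germ $v/(y-b)$ would be square integrable, a contradiction. So $\det R$ vanishes only on $\partial\tilde I$, and $\tilde W$ is of type (A).

For $r=2$, $\tilde W$ is a direct sum of weights of type (B), and $p_*$ respects direct sums up to a permutation of coordinates. This proves necessity. ∎

## 6. Proof of sufficiency

Direct sums and unimodular congruences preserve (B1) and (B2). By Lemmas 2 and 3, it remains to treat a weight $W=wR$ of type (A), without masses. We write $x$ for its variable.

On $\mathbb R$, Lemma 1(b) gives $R=X^\sharp X$ with $X$ unimodular, and we are done. So let $w$ be a Laguerre or Jacobi weight, with exponent $\alpha$ at $0$ and orthogonal polynomials $p_n$. We follow the familiar Darboux pattern of composing an intertwining operator with its adjoint, as in [8].

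**A Christoffel-type description of the orthogonal levels.** By Lemma 1(a) we may assume, with $\delta=\operatorname{diag}(\delta_i)$, that
$$x^{-\delta/2}R(x)\,x^{-\delta/2}\ \text{ tends to an invertible matrix as }x\to+\infty.\tag{6.1}$$
For $t\in\frac12\mathbb Z$, put
$$\mathcal F_t=\{f\in\mathcal P:\deg f_i\le t-\delta_i/2\ \text{ for all } i\},\qquad \mathcal V_t=\mathcal F_t\ominus\mathcal F_{t-1/2}.$$
Then $\mathcal P$ is the orthogonal sum of the finite-dimensional spaces $\mathcal V_t$, $t\ge0$.

By (6.1), $f\in\mathcal F_t$ if and only if $\deg(Rf)_i\le t+\delta_i/2$ for all $i$. Also, $f\perp\mathcal F_{t-1/2}$ if and only if each $(Rf)_i$ is $w$-orthogonal to the polynomials of degree $<t-\delta_i/2$. Therefore
$$R\mathcal V_t=\big\{h\in R\mathcal P:\ h_i\in\operatorname{span}(p_l:|l-t|\le\delta_i/2)\ \text{ for all }i\big\}.\tag{6.2}$$

**Intertwining operators.** We treat $t=n$ and $t=n+\frac12$ separately.

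For $t=n$, put $q_n=p_n$. The classical structure relation gives $\sigma p_n'\in\operatorname{span}(p_{n-1},p_n,p_{n+1})$. For fixed $j$ and large $n$,
$$\operatorname{span}(p_l:|l-t|\le j)=\{a\,q_n+b\,\sigma q_n':\ \deg a\le j,\ \deg b<j\}.$$

For $t=n+\frac12$, let $q_n$ be the orthogonal polynomials of the classical weight $xw$. Both $xq_n$ and $\frac\sigma x(x\partial+\alpha+1)q_n$ lie in $\operatorname{span}(p_n,p_{n+1})$, the second by an integration by parts. For fixed $j$ and large $n$,
$$\operatorname{span}(p_l:|l-t|\le j+\tfrac12)=\Big\{a\,xq_n+b\,\tfrac\sigma x(x\partial+\alpha+1)q_n:\ \deg a,\deg b\le j\Big\}.$$

In both formulas the inclusion $\supset$ follows from the three-term recurrence. The pair $(a,b)$ is determined by the expression, because $q_n$ is coprime to $\sigma q_n'$ and has large degree. Comparing dimensions gives equality.

In either case let $D_0$ be the classical operator with $D_0q_n=\lambda_nq_n$. The $\lambda_n$ are distinct and $|\lambda_n|\ge cn$. At an endpoint $z$, the equation $D_0q_n=\lambda_nq_n$ shows that each Taylor coefficient of $q_n/q_n(z)$ is a polynomial in $\lambda_n$.

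Since $\det R$ vanishes only on $\partial I$, membership in $R\mathcal P$ amounts to finitely many linear conditions on the jet at each endpoint separately. So (6.2) becomes a fixed finite linear system for the coefficients of the polynomials $a,b$, with entries polynomial in $\lambda_n$.

Choose a basis of its kernel over $\mathbb C(\lambda)$ with polynomial entries. It specializes to a basis at $\lambda=\lambda_n$ for all large $n$. Multiply it by a polynomial vanishing exactly at the remaining $\lambda_n$. Substitute $D_0$, acting first, for $\lambda$, and multiply on the left by $R^{-1}$.

We obtain finitely many differential operators $E_s:\mathbb C[x]\to\mathcal P$ with $E_sq_n\in\mathcal V_t$ for every $n$. For large $n$ these vectors span $\mathcal V_t$. Each $E_s$ maps polynomials to polynomials, so it has polynomial coefficients.

**Adjoints.** Let $w_0$ be $w$ or $xw$, according to the case. Then $E_s$ has an adjoint $E_s^\dagger:\mathcal P\to\mathbb C[x]$ for the weights $w_0$ and $W$. It maps $\mathcal V_t$ into $\mathbb Cq_n$ and kills the levels of the other parity.

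The formal adjoint $E_s'=w_0^{-1}E_s^*W$ has rational coefficients, with poles only in $\partial I$. Let $f\in\mathcal P$. For large $\nu$, integration by parts against $\sigma^\nu\mathbb C[x]$ shows that the polynomial $\sigma^\nu(E_s^\dagger f-E_s'f)$ is $w_0$-orthogonal to all polynomials. Hence $E_s^\dagger=E_s'$, and this is a differential operator with polynomial coefficients.

**The operator.** Summing over both cases, each with its own $D_0$, put
$$D^{(j)}=\sum_sE_s\,D_0^{2j}\,E_s^\dagger .$$
This operator satisfies (B1) and preserves each $\mathcal V_t$, so it is diagonalizable. On $\mathcal V_t$ it equals $\lambda_n^{2j}D^{(0)}$, and $D^{(0)}$ is positive definite there for large $t$.

In the monomial basis of $\mathcal F_t/\mathcal F_{t-1/2}\cong\mathcal V_t$, the matrix of $D^{(0)}$ is polynomial in $t$, for each parity of $2t$. Its inverse is rational in $t$. So the eigenvalues of $D^{(0)}$ on $\mathcal V_t$ are at least $t^{-C}$ for large $t$.

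For large $j$, the eigenvalues of $D^{(j)}$ on $\mathcal V_t$ therefore tend to infinity with $t$. This gives (B2) and completes the proof of the Theorem. ∎

## 7. Proofs of the corollaries

**Corollaries 1 and 2.** Apply Lemma 1(b) to each block of type (A). This gives $wR=X^\sharp\operatorname{diag}(r_jw)X$, where each $r_jw$ is classical up to a positive constant, which we absorb into $X$.

Under the identification in Lemma 3, multiplication by $X(y)$ is a polynomial matrix in $x$. Hence $W=T^\sharp W_0T$ with $T$ polynomial. By Proposition 7(c), $\det T\ne0$ in $\Omega$. The second-order operator for $W_0$ comes from the classical operators and Lemmas 2 and 3.

On $\mathbb R$ the only folding is the identity and $\Omega=\mathbb C$, which gives Corollary 2. ∎

**Corollary 3.** Necessity is Proposition 7(c). For sufficiency, note that on $\mathbb R$ the hypotheses force $R$ to be constant. On the other intervals, (6.1) holds with all $\delta_i=\deg R$ and without any change of basis. Each nonzero $\mathcal V_t$ is then spanned by the columns of one matrix orthogonal polynomial $P_n$. The operator of §6 therefore satisfies $D^{(j)}P_n=P_n\Lambda_n$. ∎
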